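\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Leg}{\mathrm{Leg}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}

\title{\textbf{\large Murphy's law for special Legendrian submanifolds\\ in round spheres}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
\textbf{Abstract.}
We study the local structure of the moduli space of a compact special Legendrian submanifold in a Sasaki-Einstein manifold. This space is the critical set of a real analytic function of finitely many variables. We show that, up to a smooth factor, every real algebraic singularity over $\mathbb{Q}$ occurs in the round sphere $S^{2n+1}$ for each $n\ge 4$, and every complex one occurs in $S^7$. This determines the local topological types of these moduli spaces up to Euclidean factors.
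\end{quote}

\section{Introduction}
McLean proved that compact special Lagrangian submanifolds have smooth moduli spaces~\cite{Mc}. Singular special Lagrangian submanifolds are modelled on special Lagrangian cones, and his argument does not apply to the deformations of such a cone. In this paper we ask which singularities the moduli space of cones can have.

Let $M$ be a Sasaki-Einstein manifold of dimension $2n+1$ whose metric cone has a parallel holomorphic volume form $\Omega$. Let $\eta$ be the contact form and $\psi=(i_{r\partial_r}\Omega)|_M$, so that $d\psi=(n+1)i\,\eta\wedge\psi$. An $n$-dimensional submanifold $X$ is \textit{special Legendrian} if $\eta$ and $\psi^{\rm Im}$ vanish on it, that is, if its cone is special Lagrangian. Our submanifolds are compact, connected and embedded. We write $\M_X$ for the germ at $X$ of the moduli space of special Legendrian submanifolds. The infinitesimal deformations form the eigenspace
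\[
E_X=\Ker(\Delta-2(n+1))
\]
of the Laplacian on functions~\cite{FHY,Mo}.

The main theorem of Moriyama~\cite[Theorem 1.1]{Mo} presents $\M_X$ as the intersection of two smooth infinite dimensional deformation spaces. It does not say how singular this intersection can be. Joyce conjectured that the Harvey-Lawson cones in $\C^8$ and $\C^9$ have obstructed infinitesimal deformations~\cite{Jo}, and Chen and Lien recently proved this~\cite{CL}.

A Lyapunov-Schmidt reduction of a familiar kind (compare~\cite{Si}) first makes Moriyama's description finite dimensional and analytic.

\begin{thm}\label{t1}
There is a real analytic function germ $\Psi$ on $E_X$ such that $\M_X=\{d\Psi=0\}$. Thus $\M_X$ is the intersection of two real analytic Lagrangian submanifolds of $T^*E_X$.
\end{thm}

We regard $\M_X$ as a germ of a real analytic set, without nilpotents. Two such germs are \textit{stably isomorphic} if they become analytically isomorphic after each is multiplied by some $(\R^k,0)$. Smooth factors cannot be avoided in spheres, because ${\rm SU}(n+1)$ moves $X$. Our main result is Murphy's law, in the sense of Vakil~\cite{Va}, for special Lagrangian cones in $\C^{n+1}$.

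\begin{thm}\label{t2}
Let $\Sigma\subset\R^r$ be the zero set of polynomials with rational coefficients, and let $x\in\Sigma$. For every $n\ge4$ there is a special Legendrian submanifold $X$ of the round sphere $S^{2n+1}$ such that $\M_X$ is stably isomorphic to $(\Sigma,x)$.
\end{thm}

For $n=3$ we prove the following, where $\Z_m$ denotes the centre of ${\rm SU}(m)$.

\begin{thm}\label{t3}
Let $\K=\R$ or $\C$, let $\Sigma\subset\K^r$ be the zero set of polynomials with rational coefficients, and let $x\in\Sigma$. Then $(\Sigma,x)$ is stably isomorphic to $\M_X$ for a special Legendrian submanifold $X$ of $S^7$ if $\K=\C$, and of $S^7/\Z_4$ if $\K=\R$.
\end{thm}

Up to Euclidean factors, analyticity is therefore the only restriction on the local topology.

\begin{cor}\label{c4}
Fix $n\ge4$. Up to homeomorphism and Euclidean factors, the following three classes of germs coincide: the germs $\M_X$ in all Sasaki-Einstein manifolds, the germs $\M_X$ in $S^{2n+1}$, and all germs of real analytic sets.
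\end{cor}

We do not decide whether every real singularity occurs in $S^7$ itself, and our construction does not reach $n=2$.

The singularities come from Mn\"ev's universality theorem, as in~\cite{Va}. We transfer them to holomorphic Legendrian curves in $\C\PP^3$, in analogy with Wahl's use of branch curves~\cite{Wa}. It is known that the circle bundle over such a curve is special Legendrian; see~\cite{AKM}. The difficulty is to show that it acquires no new deformations. We describe the unwanted eigenfunctions by periods, following an idea of Montiel-Ros and Ejiri-Kotani~\cite{MR,EK} (see also the period forms of~\cite{PF}), and we exclude them by a monodromy argument. A volume estimate then treats the nonlinear equation. Higher dimensions are reached through the twisted products of Castro-Li-Urbano and Haskins-Kapouleas~\cite{CLU,HK}.

Section 2 proves Theorem~\ref{t1} and gives two criteria for identifying $\M_X$. Section 3 constructs the Legendrian curves. Section 4 proves Theorem~\ref{t3} (see Theorem~\ref{compare}). The last section proves Theorem~\ref{t2} (see Theorem~\ref{susp}) and Corollary~\ref{c4}.

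\section{Deformations of special Legendrian submanifolds}
Throughout this section $X$ is a special Legendrian submanifold of $M$.

\subsection{The potential}
The structure of $M$ and the minimal submanifold $X$ are real analytic. The Legendrian neighbourhood theorem, proved by Moser's method, identifies a neighbourhood of $X$ analytically with a neighbourhood of the zero section of $J^1X$, and $\eta$ with the standard contact form. The Legendrian submanifolds near $X$ are the images of the $1$-jets $j_h$ of small functions $h$. They are special when
\[
F(h):=*\,j_h^*\psi^{\rm Im}=0 .
\]
The map $F:C^{2,\alpha}\to C^{0,\alpha}$ is analytic near $0$, and $d_0F=(n+1)-\frac12\Delta$ by~\cite[Section 4.2]{Mo}. By elliptic regularity, all the $C^k$ topologies ($k\ge1$) agree on special Legendrian submanifolds. Let ${\rm pr}$ be the $L^2$ projection onto $E_X$.

\begin{proof}[Proof of Theorem~\ref{t1}]
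By the analytic implicit function theorem, for small $u\in E_X$ there is a unique small $h_u$ with ${\rm pr}\,h_u=u$ and $F(h_u)\in E_X$. It is smooth and depends analytically on $u$. Hence $\M_X=\{u\mid F(h_u)=0\}$. Put
\[
\Psi(u)=\int_X j_{h_u}^*\psi^{\rm Re}.
\]
Since $d\psi^{\rm Re}=-(n+1)\eta\wedge\psi^{\rm Im}$, Cartan's formula gives
\[
d_u\Psi(\dot u)=-(n+1)\int_X \dot h_u\,F(h_u)=-(n+1)\int_X\dot u\,F(h_u).
\]
So $\M_X$ is the intersection of the graph of $d\Psi$ with the zero section.
\end{proof}

On $\M_X$ the function $\Psi$ is the volume. An analytic function is locally constant on its critical set, so \textit{the volume is constant on $\M_X$}.

\subsection{Families that exhaust the moduli space}

\begin{lem}\label{complete}
Let $k_s$, $s\in(\R^N,0)$, be a smooth family of functions with $k_0=0$, whose derivative at $0$ is an isomorphism onto $E_X$. Suppose that $\|F(k_s)\|_{C^{0,\alpha}}\le c\,\|{\rm pr}\,F(k_s)\|$ for a constant $c$. Then every small zero of $F$ equals $k_s$ for a small $s$.
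\end{lem}
\begin{proof}
Write the zero as $k_s+k$ with $k\perp E_X$. Then $0=F(k_s)+d_0F(k)+o(\|k\|)$, where $\|k\|$ is the $C^{2,\alpha}$ norm. Applying ${\rm pr}$ and the hypothesis, we get $F(k_s)=o(\|k\|)$. Thus $d_0F(k)=o(\|k\|)$, which forces $k=0$.
\end{proof}

Now let $X\subset S^{2m-1}$ be invariant under $\Gamma=\{1\}$ or $\Z_m$. We write $\M_X^\Gamma\subset E_X^\Gamma$ for the moduli space of $X/\Gamma$ in $S^{2m-1}/\Gamma$. It consists of the $\Gamma$-invariant deformations of $X$.

Call a smooth family $X_s$ of submanifolds \textit{analytic} if $\int_{X_s}\beta$ is analytic in $s$ for every form $\beta$ with polynomial coefficients. The family $X_u=j_{h_u}(X)$ is analytic. If $X_s$ is analytic, then so is the family $\exp(p)X_s$ with parameters $(p,s)$, $p\in\mathfrak{su}(m)$.

\begin{lem}\label{chart}
Let $X_s$, $s\in(\R^N,0)$, be an analytic family with $X_0=X$, whose normal variation at $0$ is injective. Let $S\subset\R^N$ be an analytic germ such that $s\mapsto X_s$ maps every small neighbourhood of $0$ in $S$ onto a neighbourhood of $X$ in $\M_X^\Gamma$. Then $S\cong\M_X^\Gamma$ as analytic germs.
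\end{lem}
\begin{proof}
The derivative of $\int\beta$ along a normal field $v$ is $\int_Xi_vd\beta$. If $v\neq0$, this is non-zero for some smooth $\beta$, hence for some polynomial $\beta$. So finitely many such integrals embed both $(\R^N,0)$ and $(E_X^\Gamma,0)$ analytically in one Euclidean space. The images of $S$ and $\M_X^\Gamma$ are the same germ.
\end{proof}

\section{Legendrian curves in $\C\PP^3$}
In this section and the next, $\K$ and $(\Sigma,x)$ are as in Theorem~\ref{t3}.

\subsection{The contact structure and the quadric}
Let $V=\mathbb{H}^2$, with complex structures $I,J,K$ and K\"ahler forms $\omega_I,\omega_J,\omega_K$. Holomorphic notions refer to $I$. The holomorphic symplectic form $\varpi=\omega_J+i\omega_K$ defines a contact form $\theta$ on $\PP^3=\PP(V)$ with values in $L=\OO(2)$. The map $J$ induces a real structure $\sigma$ on $\PP^3$.

Let $\Leg$ be the subscheme of the Hilbert scheme formed by the smooth curves on which $\theta$ vanishes. Let $\Leg(\R)$ be the set of $\sigma$-invariant ones. A first order Legendrian deformation $\nu$ of a curve $Z$ satisfies $d(\theta(\nu))+i_\nu d\theta=0$ on $Z$. Hence $\nu\mapsto\theta(\nu)$ identifies the sheaf of these deformations with $L_Z$.

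We recall some classical facts (see~\cite{Br,Ot}). On $W=\Ker(\varpi:\wedge^2V\to\C)\cong\C^5$ the wedge product is a symmetric form $e\cdot e'$. The map $J$ induces a real structure on $W$, and we normalize the form to be positive on $W_\R$. The quadric $Q\subset\PP(W)$ is the Lagrangian Grassmannian of $V$; let $\mathcal{S}$ be its tautological bundle. For $[v]\in\PP^3$,
\[
\ell_v=\{e\in W\mid e\wedge v=0\}=\{v\wedge y\mid\varpi(v,y)=0\}
\]
is an isotropic plane, and $\overline{\ell_v}=\ell_{Jv}$. The flag variety $\mathcal{F}=\{([v],[e])\mid e\in\ell_v\}$ is the bundle $\pi:\PP(\mathcal{S})\to Q$.
\begin{enumerate}
\item[(F1)] The map $e\mapsto e\wedge v$ gives $W/\ell\cong\Omega^1_{\PP^3}(2)$.
\item[(F2)] Along a Legendrian curve, derivatives of sections of $\ell$ lie in $\ell^\perp$. The pull-back of $\theta$ to $\mathcal{F}$ is a section of $\pi^*\Omega^1_Q\otimes L$ with kernel $\ell_v^\perp/e$, and it induces $T_Q\cong\pi_*L$.
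\item[(F3)] We have $\det\mathcal{S}=\OO_Q(-1)$, and the skew matrix $e$ gives a resolution $0\to\OO(-1)^4\to V^*\otimes\OO\to\mathcal{S}^*\to0$ on $\PP(W)$.
\end{enumerate}

\subsection{Threefolds with prescribed deformations}
The following is a variant of constructions in~\cite{Va,AZ}.

\begin{prop}\label{threefold}
There are a smooth projective family over a $\K$-scheme $B$ and a point $b\in B(\K)$ such that the fibre $T$ over $b$ is a rational threefold, $B\to{\rm Def}(T)$ is formally smooth at $b$, and $(B(\K),b)$ is stably isomorphic to $(\Sigma,x)$.
\end{prop}
\begin{proof}
We use Mn\"ev's theorem in Lafforgue's form~\cite[Th\'eor\`eme 1.14]{La}. A configuration scheme $\mathcal{C}$ parametrizes distinct points $p_i\in\PP^2$ of which exactly some prescribed triples are collinear. For every affine scheme $\mathcal{X}$ of finite type over $\Z$, there is such a $\mathcal{C}$ with a free ${\rm PGL}_3$-action, whose quotient is an open subset of $\mathcal{X}\times\mathbb{A}^k$ surjecting onto $\mathcal{X}$.

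Take $\mathcal{X}$ with $\mathcal{X}(\K)=\Sigma$. The fibre of this open set over $x$ has a $\K$-point. That point lifts to $\mathcal{C}(\K)$, since a form of $\PP^2$ with a marked rational point is $\PP^2$.

Let $S$ be the blow-up of $\PP^2$ at the $p_i$, and let $C_j$ be the strict transforms of the lines containing at least three $p_i$. For distinct $s_j\in\PP^1$, let $T$ be the blow-up of $S\times\PP^1$ along the disjoint curves $C_j\times\{s_j\}$. Let $B$ be the scheme of the data $(p_i,s_j)$. It is smooth over $\mathcal{X}$, which gives the last assertion.

If $\widetilde N$ is the blow-up of a smooth projective variety $N$ along a smooth centre $D$ of codimension at least two, then ${\rm Def}(N,D)\to{\rm Def}(\widetilde N)$ is smooth~\cite{Ho,AZ}. Indeed, the derived direct image of $T_{\widetilde N}$ is the sheaf of vector fields tangent to $D$. We apply this twice, starting from the rigid variety $\PP^2\times\PP^1$. A deformation of a constant map from $\PP^1$ is constant. So over an Artin ring the centres deform to $\{p_i'\}\times\PP^1$ and $C_j'\times\{s_j'\}$. Since $H^1(\OO_S)=0$, the line bundle of $C_j$ extends uniquely. Hence $C_j'$ is defined by a linear form vanishing at the relevant $p_i'$, and $(p_i',s_j')$ is a point of $B$.
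\end{proof}

\subsection{Construction of the curves}
Let $H$ be a high power of a relatively ample line bundle defined over $\K$. We require that, on $T$, it generates $2$-jets at each point and $1$-jets at each pair of points, that $K_T+H$ is ample, that $H^i(T,H)=0$ for $i>0$, and that $H^2(T,T_T(-2H))=0$.

Put $\mathbb{A}=H^0(T,H)\otimes W$. A general $f\in\mathbb{A}$ defines a finite morphism $T\to\PP(W)$ transverse to $Q$. Let $Y=f^{-1}(Q)\in|2H|$, and let $\pi:P=Y\times_Q\mathcal{F}\to Y$ be the induced $\PP^1$-bundle. By (F2), the pull-back of $\theta$ to $P$ is a section of the rank two bundle $\pi^*\Omega^1_Y\otimes L$. We denote its zero scheme by $Z_f$.

\begin{prop}\label{curve}
For $f$ in a non-empty Zariski open set $U\subset\mathbb{A}$, the projection to $\PP^3$ embeds $Z=Z_f$ as a smooth connected Legendrian curve. Moreover $H^0(Z,\OO(1))=V^*$, and $Z$ lies on no quadric.
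\end{prop}
\begin{proof}
Let $\mathcal{E}\subset\mathbb{A}\times T\times\mathcal{F}$ be the set of $(f,t,[v],[\xi])$ with
\begin{equation}\label{inc}
f(t)\in\ell_v,\qquad d(\xi\cdot f)_t=0 .
\end{equation}
These are six independent linear conditions on $f$. So $\mathcal{E}$ is a vector bundle over the $7$-dimensional variety $T\times\mathcal{F}$.

On $P$ consider the map $\ell\to\Omega^1_T\otimes H$, $\xi\mapsto d(\xi\cdot f)$. It sends $f(t)$ to a generator of the conormal line of $Y$. By (F2), $Z_f$ is the scheme on which this map has rank one, and there its kernel is a line bundle. Hence $Z_f$ is isomorphic to the fibre of $\mathcal{E}$ over $f$. For general $f$ it is therefore a smooth curve, possibly empty.

Two points of $Z_f$ with the same $[v]$ have $t_1\neq t_2$. This imposes $12$ conditions on $f$, while $([v],t_1,[\xi_1],t_2,[\xi_2])$ has $11$ parameters. A non-zero tangent vector of $Z_f$ with $\dot v=0$ has $\dot t\neq0$ and satisfies
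\[
\partial_{\dot t}f\in\ell_v,\qquad d(\dot\xi\cdot f)+\partial_{\dot t}\,d(\xi\cdot f)=0 .
\]
In addition to (\ref{inc}), these are two conditions on the $1$-jet and three on the second derivatives. So there are $11$ conditions, while a point of $T\times\mathcal{F}$ and $[\dot t:\dot\xi]\in\PP^3$ give $10$ parameters. Hence $Z_f\to\PP^3$ is an embedding for general $f$. It is Legendrian by definition.

We use the Koszul resolution
\begin{equation}\label{koszul}
0\to K_Y^{-1}\otimes L^{-2}\to T_Y\otimes L^{-1}\to\mathcal{I}_Z\to0
\end{equation}
on $P$. It gives
\[
H^i(P,\mathcal{I}_Z(1))=H^{i+1}(P,K_Y^{-1}\otimes\OO(-3))=H^i(Y,f^*\mathcal{S}^*(-K_T-4H)).
\]
By (F3) and Kodaira vanishing on $T$, this is zero for $i=0,1$, and also $H^0(Y,f^*\mathcal{S}^*)=V^*$. Thus $H^0(Z,\OO(1))=V^*$, and $Z$ is not empty.

By adjunction $K_Z=2K_Y+H+L$, which is ample. So each component has genus at least two and contributes at least three to $h^0(\OO(1))$. Hence $Z$ is connected. If a quadric vanishes on $Z$, its Hamiltonian vector field in $\mathfrak{sp}(V)$ is tangent to $Z$, and so vanishes on $Z$. Then $Z$ lies in an eigenspace. As $Z$ spans $\PP^3$, the field and the quadric are zero.
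\end{proof}

\subsection{Deformations of the curves}
If $\K=\R$ and $f$ is real, then $Z_f$ is $\sigma$-invariant.

\begin{prop}\label{leg}
For $f\in U(\K)$, the germ $(\Leg(\K),Z_f)$ is stably isomorphic to $(\Sigma,x)$.
\end{prop}
\begin{proof}
The spaces $\mathbb{A}$ form a vector bundle $\mathcal{B}$ over $B$ near $b$. Near $(b,f)$ our construction is a morphism $\mathcal{B}\to\Leg$ defined over $\K$. It suffices to show that it is smooth.

Let $\mathcal{N}_T=f^*T_{\PP(W)}/T_T$ and $\mathcal{N}_Y=f^*T_Q/T_Y$. Transversality gives the first sequence below. The second is obtained by twisting (\ref{koszul}) by $L$, applying $\pi_*$, and using (F2) and $R^1\pi_*L^{-1}=\OO_Y(-H)$:
\begin{gather*}
0\to\mathcal{N}_T(-2H)\to\mathcal{N}_T\to\mathcal{N}_Y\to0,\\
0\to\OO_Y(-K_Y-H)\to\mathcal{N}_Y\to\pi_*L_Z\to0 .
\end{gather*}
Both kernels have $H^1=0$. For the second this is Kodaira vanishing. For the first it follows from the Euler sequence and $H^1(-H)=H^2(-2H)=H^2(T_T(-2H))=0$. So the composite $\rho:\mathcal{N}_T\to\pi_*L_Z$ is surjective and $H^1(\Ker\rho)=0$.

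Let $A'\to A$ be an extension of local Artin rings with one-dimensional kernel. Take an $A$-point of $\mathcal{B}$, giving $f_A:T_A\to\PP(W)$ and $Z_A$, and a Legendrian lift $Z_{A'}$ of $Z_A$. The local lifts of $(T_A,f_A)$ to $A'$ have no automorphisms, because $df$ is generically injective. So they form a torsor $\mathcal{D}$ under $\mathcal{N}_T$, as in~\cite{Ho}. The construction of $Z_f$ is local on $T$. Comparing its result with $Z_{A'}$, we obtain a map of sheaves $\mathcal{D}\to\pi_*L_Z$.

This map is $\rho$-equivariant. Indeed, changing a lift by $\nu\in\mathcal{N}_T$ changes the map $Y\to Q$ by the image of $\nu$ in $\mathcal{N}_Y$. It also moves the zero scheme inside $P$. The latter motion is annihilated by $\theta$, since the pull-back of $\theta$ to $P$ vanishes at the points of $Z$.

The preimage of $0$ is thus a torsor under $\Ker\rho$, and so it has a global section $(T_{A'},f_{A'})$. By Proposition~\ref{threefold}, $T_{A'}$ comes from a lift of the $A$-point of $B$. Since $H^1(\OO_T)=0$, the isomorphism $f_A^*\OO(1)\cong H$ extends over $A'$. This gives the required $A'$-point of $\mathcal{B}$.
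\end{proof}

\subsection{Monodromy}
Let $G\subset{\rm Sp}(H^1(Z,\C))$ be the Zariski closure of the monodromy group of the family $\mathcal{Z}\to U$ of the curves $Z_f$. It does not change when $U$ is shrunk. Let $D$ be the operator equal to $1$ on $H^{1,0}(Z)$ and to $-1$ on $H^{0,1}(Z)$.

We use three results of Deligne on a smooth projective family over a smooth variety~\cite[4.1.1, 4.1.2, 4.2.6]{De}. Monodromy invariant classes come from any smooth compactification of the total space. They form a constant sub-Hodge structure. The monodromy representation is semisimple.

\begin{prop}\label{mono}
The operator $D$ lies in the Lie algebra $\mathfrak{g}$ of $G$.
\end{prop}
\begin{proof}
At a general point of $\mathcal{E}$ the map $f$ is an immersion at $t$, and then $t$ determines $[\xi]$ and $[v]$. After shrinking $U$, the locus $t_1=t_2$ in $\mathcal{Z}\times_U\mathcal{Z}$ is therefore the union of the diagonal and a set of codimension at least two. By (\ref{inc}), its complement is open in a vector bundle over an open subset of $(T\times\mathcal{F})^2$. Hence $\mathcal{Z}\times_U\mathcal{Z}$ is rational, and its Picard group is generated by the diagonal and by pull-backs from the two factors.

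The second cohomology of a smooth projective rational variety is spanned by divisors. So the invariant part of $H^1(Z)\otimes H^1(Z)$ is spanned by the K\"unneth component of the diagonal. In other words, only scalars commute with $G$.

On a finite cover of $U$ the monodromy group has closure $G^0$, the identity component. The $G^0$-invariant tensors on $H^1(Z)$ thus form constant Hodge structures. Hence, for $\gamma$ in the monodromy group, $\gamma D\gamma^{-1}-D$ annihilates all these tensors. A reductive group is the stabilizer of its invariant tensors, so $\gamma D\gamma^{-1}-D\in\mathfrak{g}$. The class of $D$ in $\mathfrak{sl}(H^1)/\mathfrak{g}$ is therefore $G$-invariant. By complete reducibility it lifts to an invariant element of $\mathfrak{sl}(H^1)$, which must be zero.
\end{proof}

\section{Special Legendrian submanifolds in $S^7$}
We give $S^7\subset V$ the Sasaki-Einstein structure of the \textit{other} complex structure $J$, with
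\[
\Omega=\tfrac12(\omega_I-i\omega_K)^2,\qquad \Omega^{\rm Im}=-\omega_I\wedge\omega_K .
\]
For $Z=Z_f$, let $C\subset V\setminus\{0\}$ be the cone over $Z$ and let $X=X(Z)=C\cap S^7$. Both $\omega_J$ and $\omega_K$ vanish on $C$, so $X$ is special Legendrian. \textit{Weights} and \textit{averages} refer to the circle action $e^{\vartheta I}$, and \textit{degrees} to dilations.

\subsection{Infinitesimal deformations}
Functions of weight $k\ge0$ on $X$ are sections of $\OO_Z(k)$, and on them $\Delta=2\overline\partial^*\overline\partial+k(k+2)$. With Proposition~\ref{curve} this gives the following.

\begin{lem}\label{weights}
Every odd eigenfunction on $X$ with eigenvalue $3$ is linear. Every $u\in E_X$ has the form $u_0+u_1+\re h$, where $u_0\in E_X$ has weight zero, $u_1\in E_X$ is odd, and $h\in H^0(Z,L)$. \hfill$\Box$
\end{lem}

Let $\phi:\PP^3\to S^4\subset W_\R$ be the twistor projection. For $|v|=1$ it is a constant multiple of the $W$-component of $v\wedge Jv$. Its components are traceless $J$-Hermitian forms, that is, Hamiltonians of elements of $\mathfrak{su}(V,J)$. So they restrict to elements of $E_X$ of weight zero.

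We have $W=\ell\oplus\C\phi\oplus\overline\ell$ and $\ell^\perp=\ell\oplus\C\phi$. Differentiating $\phi\cdot\ell=0$ and $\phi\cdot\phi=1$ gives $\overline\partial\phi\in\ell$, and hence $\partial\phi\in\overline\ell$.

\begin{prop}\label{even}
For $f$ in a dense subset of $U(\K)$, every element of $E_X$ of weight zero is $e\cdot\phi$ for some $e\in W_\R$.
\end{prop}
\begin{proof}
Let $\langle\, ,\rangle$ be the cup product on $H^1(Z,W)$. Let $\Lambda$ be the space of classes of closed $W$-valued $1$-forms $\alpha$ with $\alpha^{1,0}\in\ell^\perp$ and $\alpha^{0,1}\in\ell$. It is isotropic. It is the image of the first hypercohomology of the algebraic complex $d:\ell\to\ell^\perp\otimes K_Z$. So, after shrinking $U$, the spaces $\Lambda=\Lambda_f$ form a holomorphic subbundle.

\textit{Step 1. The pairing $\Lambda\times\overline\Lambda\to\C$ is non-degenerate for a dense set of $f\in U(\K)$.}
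Suppose that it is degenerate throughout a neighbourhood of $f_0$ in $U(\K)$, and trivialize the cohomology by flat sections. By Proposition~\ref{mono}, $g=\exp(\pi iD/4)$ lies in $G$. Its square acts by $i$ on $H^{1,0}$ and by $-i$ on $H^{0,1}$, so
\begin{equation}\label{pos}
\langle g^2a,\overline a\rangle>0\qquad\text{for }0\neq a\in H^1(Z,W).
\end{equation}

Let $\K=\C$. The determinant of the pairing $\Lambda_f\times\overline{\Lambda_{f'}}\to\C$ is holomorphic in $(f,\overline{f'})$ and vanishes for $f=f'$, so it vanishes identically. Fix $f'=f_0$ and continue $f$ along loops. We find that $\gamma\Lambda_{f_0}$ and $\overline{\Lambda_{f_0}}$ pair degenerately for every $\gamma$ in the monodromy group, and hence for every $\gamma\in G$. For $\gamma=g^2$ this contradicts (\ref{pos}).

Let $\K=\R$. For real $f$ we have $\overline{\Lambda_f}=\sigma^*\Lambda_f$, because $\overline{\ell_v}=\ell_{Jv}$. Here $\sigma^*$ is the complex linear pull-back, which is constant in our trivialization. So the bilinear form $\langle a,\sigma^*a'\rangle$ is degenerate on $\Lambda_f$ for real $f$ near $f_0$, and therefore for complex $f$ near $f_0$. As before, it is degenerate on $\gamma\Lambda_{f_0}$ for all $\gamma\in G$. But $\sigma^*$ anticommutes with $D$, so $\langle ga,\sigma^*ga'\rangle=\langle g^2a,\sigma^*a'\rangle$. This again contradicts (\ref{pos}).

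\textit{Step 2.} Take $f$ as in Step 1. Then $\Lambda\cap\overline\Lambda=0$, since $\overline\Lambda$ is isotropic. Let $u\in E_X$ have weight zero, and put
\[
\alpha=\phi\,\partial u+u\,\overline\partial\phi
\]
on $Z$. As $u$ and $\phi$ have the same eigenvalue, $d\alpha=u\,\partial\overline\partial\phi-\phi\,\partial\overline\partial u=0$. So $[\alpha]\in\Lambda$. Since $\alpha+\overline\alpha=d(u\phi)$, we also have $[\alpha]\in\overline\Lambda$. Hence $\alpha=de$ for a map $e:Z\to W$. Because $\overline\partial e\in\ell$, it defines a holomorphic section of $W/\ell$.

By (F1), the Euler sequence and Proposition~\ref{curve},
\[
H^0(Z,W/\ell)=\Ker\bigl(V^*\otimes V^*\to H^0(Z,L)\bigr)=\wedge^2V^*
\]
has dimension six. The constants $W$ inject into this space, as $Z$ is not a line. By (F2), $\partial$ induces an operator from $W/\ell$ to $(W/\ell^\perp)\otimes K_Z$. It kills the constants and $e$. It does not kill the holomorphic section $\phi$, since $\partial\phi\in\overline\ell$ and the fibres of $\phi$ are lines. So $W$ and $\phi$ span the space, and $e$ is constant modulo $\ell$. Finally $u\phi-e-\overline e$ is constant. Taking the product with $\phi$ gives the assertion.
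\end{proof}

\begin{prop}\label{odd}
For $f$ in a non-empty open subset of $U(\C)$, the space $E_X$ contains no non-zero odd function.
\end{prop}
\begin{proof}
The condition is open. Take $f\in U$ and general unitary coordinates with $\varpi=dz_0\wedge dz_3+dz_1\wedge dz_2$. Then $z_0$ has $d=\deg Z$ simple zeros on $Z$, and $z_1\neq0$ at each of them. The matrix $g_\varepsilon={\rm diag}(1,\varepsilon,\varepsilon^2,\varepsilon^3)$ is conformally symplectic. We have $g_\varepsilon Z=Z_{g_\varepsilon f}$, and $g_\varepsilon f\in U$ for all but finitely many $\varepsilon$.

Near each zero of $z_0$ put $z_0/z_1=\varepsilon y$. There $g_\varepsilon Z$ is parametrized by $[y:1:O(\varepsilon):O(\varepsilon^2)]$. So $X(g_\varepsilon Z)$ contains $d$ disjoint pieces, each converging smoothly on compact sets to a great sphere $S^3$ minus a circle. The total volume is $d\Vol(S^3)$, so these pieces exhaust it.

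Suppose that $u_\varepsilon$ are odd eigenfunctions with eigenvalue $8$ and $L^2$ norm one, where $\varepsilon\to0$. The functions $r^2u_\varepsilon$ are harmonic on minimal cones in $\R^8$, so the mean value inequality bounds the $u_\varepsilon$ uniformly. On some piece, a subsequence therefore converges to a non-zero bounded odd solution of $\Delta u=8u$. It extends across the circle, which has codimension two. But the eigenfunctions on $S^3$ with eigenvalue $8$ are even.
\end{proof}

\subsection{Comparison of the two moduli spaces}
If $\K=\R$, put $\Gamma=\Z_4=\langle J\rangle$ and choose $f$ as in Proposition~\ref{even}. If $\K=\C$, put $\Gamma=\{1\}$ and choose $f$ satisfying both Propositions~\ref{even} and~\ref{odd}.

The map $v\mapsto a=i_v\omega_J|_C$ identifies normal fields of $X$ with real $1$-forms of degree two on $C$. Since $2a^{1,0}=i_v\varpi|_C$ and $\varpi$ has weight two, $v$ has average zero exactly when $a^{1,0}$ has no component of weight two. Let $\mathcal{P}$ be the space of normal fields corresponding to the forms $d(r^2e\cdot\phi)$, $e\in W_\R$. They have average zero. Choose a subspace $\mathfrak{p}\subset\mathfrak{su}(V,J)$ which maps isomorphically onto $\mathcal{P}$.

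\begin{thm}\label{compare}
We have $\M_X^\Gamma\cong(\mathfrak{p},0)\times(\Leg(\K),Z)$.
\end{thm}
\begin{proof}
By the implicit function theorem, every element of $\M_X^\Gamma$ near $X$ is $\exp(p)X_v$. Here $p\in\mathfrak{p}$ is small, and $X_v\in\M_X^\Gamma$ is the normal graph of a small field $v\perp\mathcal{P}$. Write $v=v_0+w$, where $v_0$ is the average of $v$. Then $w\perp\mathcal{P}$. We claim that $w=0$. If not, take a sequence of such $v\to0$ with $\delta=\|w\|_{C^{2,\alpha}}\neq0$.

\textit{Step 1. A limit of $w/\delta$.} Let $\mathcal{H}$ be the Euler-Lagrange operator of the volume of normal graphs, and let $\mathcal{J}=d_0\mathcal{H}$. Both are circle equivariant. As $X_v$ is minimal,
\[
0=\mathcal{H}(v_0)+\mathcal{J}w+o(\delta)\quad\text{in }C^{0,\alpha}.
\]
Subtracting the average gives $\mathcal{J}w=o(\delta)$. So a subsequence of $w/\delta$ converges in $C^{2,\alpha}$ to a field $\hat w\neq0$, which has average zero and is orthogonal to $\mathcal{P}$. Put $a=i_{\hat w}\omega_J|_C$.

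\textit{Step 2. The cone over $X_{v_0}$ is almost holomorphic.} Let $\varphi(s)=\Vol(X_{v_0+sw})$. We have $\varphi'(0)=0$ by circle invariance, $\varphi'(1)=0$ by minimality, and $\varphi'''=O(\delta^3)$. Hence $\varphi(0)-\varphi(1)=O(\delta^3)$. The volume is constant on $\M_X$, so
\[
\Vol(X_{v_0})-\Vol(X)=O(\delta^3).
\]
Now $X_{v_0}$ is the circle bundle over a surface $Z_0\subset\PP^3$ homologous to $Z$. If $\chi$ is its K\"ahler angle, the left side equals $2\pi\int_{Z_0}(1-\cos\chi)$. Let $I_0$ be the almost complex structure on the cone over $X_{v_0}$ which is $I$ on the complex lines through $0$, and the positive rotation by a right angle on their orthogonal planes. On unit tangent vectors $|I-I_0|^2\le2(1-\cos\chi)$. Thus
\begin{equation}\label{almost}
\|I-I_0\|_{L^2(X_{v_0})}=o(\delta).
\end{equation}

\textit{Step 3. The limiting equations.} Let $\varpi_0$ be the pull-back of $\varpi$ to $C$ by the graph map of $v_0$. It is closed, of weight two and degree two. Since $\omega_J$ vanishes on the cone over $X_v$, we have $\re\varpi_0+\delta\,da=o(\delta)$. A form of weight two is recovered from its real part by a rotation. So $\varpi_0/\delta$ converges, uniformly along $X$, to a closed form $\beta$ with $\re\beta=-da$. By (\ref{almost}), and because $I_0\to I$ uniformly, $\beta(I\cdot,\cdot)=i\beta$. So $\beta$ is a holomorphic $2$-form on $C$.

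The pull-back of $\Omega^{\rm Im}/\delta$ by the graph map of $v_0$ tends to $-\omega_I\wedge\im\beta$, which is zero by type. Since $\Omega^{\rm Im}$ vanishes on the cone over $X_v$, its linearization along $\hat w$ vanishes. By McLean's formula this means $d^*a=0$.

\textit{Step 4. The contradiction.} The holomorphic form $b=\frac12i_{r\partial_r}\beta$ has weight two and satisfies $db=\beta$ and $d^*b=0$. So $a+\re b$ is closed, coclosed and of degree two. Hence it equals $d(r^2u)$ for some $u\in E_X$. The function $u$ is even: for $\K=\R$ because $-1\in\Gamma$, and for $\K=\C$ by Proposition~\ref{odd}. By Lemma~\ref{weights} and Proposition~\ref{even}, $r^2u=r^2e\cdot\phi+\re h$ with $h$ holomorphic of weight two. Then
\[
a^{1,0}=\partial(r^2e\cdot\phi)+\tfrac12(dh-b).
\]
The last term is the component of weight two, so it vanishes. Thus $\hat w\in\mathcal{P}$, a contradiction. This proves the claim.

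The cone over $X_v$ is therefore circle invariant. So $\omega_K$ vanishes on it together with $\omega_J$, and it is the cone over a curve $Z'\in\Leg(\K)$ near $Z$. Conversely, $\exp(p)X(Z')\in\M_X^\Gamma$ for all such $p$ and $Z'$.

Embed the germ of $\Leg$ in its tangent space $H^0(Z,L)$, over $\K$. Locally on $Z$, the universal curve is given by holomorphic functions which extend to this space. Write the extensions as normal graphs over $Z$ and glue them by a partition of unity on $Z$. We get surfaces $Z_s$ depending real analytically on $s$, which extend the universal family and have normal variation $s$. The family $\exp(p)X(Z_s)$ is analytic. Its normal variation is injective, since $\mathcal{P}$ contains no non-zero invariant field. Lemma~\ref{chart} now gives the theorem.
\end{proof}

Theorem~\ref{t3} follows from Theorem~\ref{compare} and Proposition~\ref{leg}.

\section{Spheres of higher dimension}
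In this section we realize $\M_X^{\Z_m}$, up to a smooth factor, as a full moduli space in the next sphere.

\begin{defi}{\rm
Let $m\ge4$ and $\zeta=e^{2\pi i/m}$. A $\Z_m$-invariant special Legendrian submanifold $X\subset S^{2m-1}$ is \textit{admissible} if every complex function $u$ on $X$ with $\Delta u=(m-1)u$ and $u(\zeta x)=\zeta u(x)$ is the restriction of a complex linear function.}
\end{defi}

For $\K=\R$, the submanifold of Theorem~\ref{compare} is admissible by Lemma~\ref{weights}. From now on $X$ is any admissible submanifold.

\subsection{Twisted products}
Following~\cite{CLU,HK}, consider the curves $w=(w_1,w_2)$ in $S^3$ with
\[
\dot w_1=\overline w_1^{\,m-1}\overline w_2,\qquad \dot w_2=-\overline w_1^{\,m}.
\]
For any Legendrian submanifold $X'\subset S^{2m-1}$, the map
\begin{equation}\label{twist}
\R\times X'\to S^{2m+1},\qquad(t,x)\mapsto(w_1(t)x,w_2(t))
\end{equation}
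is a Legendrian immersion. Put $y=|w_1|^2$. The induced metric is $y^{m-1}dt^2+y\,g_{X'}$, and the form $\psi$ of $S^{2m+1}$ pulls back to $\pm y^{m-1}dt\wedge\psi|_{X'}$.

Put $R=w_1^mw_2$ and $q(y)=y^m(1-y)$. Then $\dot y=2\re R$ and $\dot R=q'(y)$. So $\tau=\im R$ is constant, and
\[
\dot y^2=4(q(y)-\tau^2),\qquad \frac{d}{dt}\arg w_1=-\frac{\tau}{y},\qquad\frac{d}{dt}\arg w_2=\frac{\tau}{1-y}.
\]
Let $y_*=m/(m+1)$ and $0<\tau<\tau_*=q(y_*)^{1/2}$. Then $y$ has a least period $\Pi$, and we place a minimum of $y$ at $t=0$. Since $\arg R$ stays in $(0,\pi)$,
\[
w(t+\Pi)=(e^{-i\Theta/m}w_1(t),e^{i\Theta}w_2(t)),\qquad\Theta(\tau)=\int_0^\Pi\frac{\tau\,dt}{1-y}.
\]

The analytic function $\Theta$ is not constant. Linearization at $y_*$ gives $\Theta\to\pi\sqrt{2y_*}$ as $\tau\to\tau_*$, while $\Theta\to\pi$ as $\tau\to0$. To see the second limit, fix a small $\varepsilon$. The passage through $\{y\ge\varepsilon\}$ takes bounded time, so $\arg w_1$ changes by $o(1)$ and $\arg R$ by $\pi-o(1)$. On $\{y\le\varepsilon\}$ the function $\arg R$ is monotone, and $|d\arg w_2|\le\varepsilon\,|d\arg R|$.

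We call $\tau$ \textit{closing} if $\Theta=2\pi p/N$, where $N>1$ is a power of $m(m+1)$ and $p\equiv1$ modulo $m(m+1)$. Then $w(t+N\Pi)=(\zeta^{-1}w_1(t),w_2(t))$. If $X'$ is $\Z_m$-invariant, (\ref{twist}) descends to the mapping torus
\[
\widetilde{X'}=(\R\times X')\big/\bigl((t,x)\sim(t+N\Pi,\zeta x)\bigr).
\]
Its image is $\Z_{m+1}$-invariant. Indeed, any $\zeta'\in\Z_{m+1}$ equals $e^{ik\Theta}$ for some integer $k$, and then $e^{-ik\Theta/m}\in\zeta'\Z_m$.

\begin{lem}\label{embed}
There are arbitrarily small closing values $\tau$ for which $\Theta'(\tau)\neq0$ and $\widetilde X$ is embedded.
\end{lem}
\begin{proof}
Only finitely many $e^{i\vartheta}$ satisfy $X\cap e^{i\vartheta}X\neq\emptyset$. Indeed, $\{(x,e^{i\vartheta})\in X\times S^1\mid e^{i\vartheta}x\in X\}$ is a compact analytic set, and $d\vartheta=0$ on each of its strata because $X$ is Legendrian.

Suppose that $(t,x)$ and $(t',x')$ have the same image. Then $y(t)=y(t')$, so $R(t')$ is $R(t)$ or $-\overline{R(t)}$. If $R(t')=R(t)$, then $t'-t\in\Pi\Z$. The equality of the values of $w_2$ gives $t'-t\in N\Pi\Z$, and the two points agree in $\widetilde X$.

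Otherwise $\{t,t'\}\equiv\{t_1,-t_1\}$ modulo $\Pi$, with $0<t_1<\Pi/2$. Put $\chi=\arg R(t_1)\in(0,\pi/2)$. Since $R(t')/R(t)=(w_1(t')/w_1(t))^m$, the angle $\chi$ lies in a finite set depending only on $X$. Moreover
\[
q(y(t_1))=\frac{\tau^2}{\sin^2\chi},\qquad g:=\int_{-t_1}^{t_1}\frac{\tau\,dt}{1-y}\in\frac{2\pi}{N}\Z .
\]
For each $\chi$ and $0<\tau<\tau_*\sin\chi$, the first equation has two solutions $t_1$. They give analytic functions $g=g_\chi^\pm(\tau)$. As $\tau\to\tau_*\sin\chi$, the value $y(t_1)$ tends to $y_*$ with a square root singularity. So the derivatives of $g_\chi^\pm$ are unbounded, whereas $\Theta$ is analytic there. Hence no $g_\chi^\pm$ is an affine function of $\Theta$ on any interval.

We may thus choose an interval, as close to $0$ as we wish, on which $\Theta'\neq0$ and each of the finitely many arcs $(\Theta,g_\chi^\pm)$ has non-zero curvature. By Jarn\'{\i}k's theorem~\cite{Ja}, a strictly convex arc contains $O(N^{2/3})$ points of $(\frac{2\pi}{N}\Z)^2$. The number of closing values with denominator $N$ in the interval grows linearly in $N$. So for large $N$ one of them gives no double point.
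\end{proof}

\subsection{Deformations of twisted products}
Let $\mathfrak{q}$ be the orthogonal complement of $\mathfrak{su}(m)$ in $\mathfrak{su}(m+1)$. Its Hamiltonians restrict on $\widetilde X$ to the span of $y-y_*$ and the functions $\re(w_1\overline w_2\,l(x))$, with $l$ complex linear. This restriction is injective, because a Lagrangian cone spans $\C^m$.

\begin{prop}\label{spec}
If $\tau$ in Lemma~\ref{embed} is small enough, then $\widetilde X$ is admissible and $E_{\widetilde X}=y\,E_X^{\Z_m}\oplus\mathfrak{q}$.
\end{prop}
\begin{proof}
We determine the eigenfunctions on $\widetilde X$ with eigenvalue $k(k+m-1)$ for $k=1,2$. They are sums of products $G(t)u(x)$, where $\Delta u=\lambda u$, $u(\zeta x)=\mu u(x)$, $G(t+N\Pi)=\mu^{-1}G(t)$, and
\begin{equation}\label{hill}
\ddot G+y^{m-1}\Bigl(k(k+m-1)-\frac{\lambda}{y}\Bigr)G=0 .
\end{equation}
In particular $G$ is periodic.

Let $\lambda=\nu(\nu+m-2)$ with $\nu>0$, and let $G$ be a real periodic solution with $\max|G|=1$. At a maximum of $|G|$, (\ref{hill}) gives $y\ge\lambda/(k(k+m-1))$. So only finitely many $\lambda$ can occur. Suppose that one of them occurs for a sequence $\tau\to0$. The maximum of $|G|$ is at bounded distance from a maximum of $y$. After translating $t$, we obtain in the limit a non-zero bounded solution for $\tau=0$, where $y=\cos^2s$, $\dot s=\cos^{m-1}s$ and $|s|<\pi/2$.

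Writing this solution as $\cos^\nu\!s\cdot g(\sin s)$, we get Gegenbauer's equation
\[
(1-z^2)g''-(2\nu+m)zg'+(k-\nu)(k+\nu+m-1)g=0 ,
\]
with $g$ regular at $z=\pm1$. Hence $k-\nu$ is a non-negative integer. So for small $\tau$ only the following cases remain. We use that linear functions and traceless Hermitian forms are eigenfunctions on $\widetilde X$.
\begin{itemize}
\item $k=1$, $\lambda=0$. The solutions are spanned by $w_2,\overline w_2$, and $u$ is constant.
\item $k=1$, $\lambda=m-1$. The solutions are spanned by $w_1,\overline w_1$, for which $\mu=\zeta,\overline\zeta$ respectively. Since $\zeta\neq\overline\zeta$ and $X$ is admissible, we obtain only $w_1l(x)$ and its conjugate.
\item $k=2$, $\lambda=m-1$. In the same way we obtain only $w_1\overline w_2\,l(x)$ and its conjugate.
\item $k=2$, $\lambda=2m$. One solution is $y$, and the other, $y\int y^{-2}dt$, is unbounded. So $\mu=1$, and we obtain $y\,E_X^{\Z_m}$.
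\item $k=2$, $\lambda=0$. One solution is $y-y_*$. Another is the Hamiltonian $G=\im(\overline w_1\partial_\tau w_1+\overline w_2\partial_\tau w_2)$ of the variation in $\tau$. It satisfies $G(t+\Pi)-G(t)=-\Theta'(\tau)(y-y_*)/y_*$, so it is unbounded.
\end{itemize}
The first two cases show that all eigenfunctions with eigenvalue $m$ are real linear, so $\widetilde X$ is admissible. The last three give $E_{\widetilde X}$.
\end{proof}

\begin{thm}\label{susp}
For $\tau$ as in Proposition~\ref{spec},
\[
\M_{\widetilde X}=\M_{\widetilde X}^{\Z_{m+1}}\cong\M_X^{\Z_m}\times(\R^{2m+1},0).
\]
\end{thm}
\begin{proof}
Let $X_u$, $u\in E_X^{\Z_m}$, be the $\Z_m$-invariant Legendrian family of Section 2, and put $e=F(h_u)\in E_X^{\Z_m}$. Consider the $\Z_{m+1}$-invariant Legendrian submanifolds
\[
\exp(\kappa)\widetilde{X_u},\qquad s=(\kappa,u)\in\mathfrak{q}\times E_X^{\Z_m}.
\]
This family is analytic, because integration over $t\in[0,N\Pi]$ turns a polynomial form on $\C^{m+1}$ into one on $\C^m$. It consists of the $1$-jets of functions $k_s$ on $\widetilde X$. By Proposition~\ref{spec}, the derivative of $k_s$ at $0$ is an isomorphism onto $E_{\widetilde X}$.

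Let $\widetilde F$ be the operator of Section 2 for $\widetilde X$. The formula for the pull-back of $\psi$ by (\ref{twist}) gives
\[
\widetilde F(k_s)\,{\rm vol}_{\widetilde X}=\pm\varphi_s^*(e\,{\rm vol}_{\widetilde X}),
\]
where the reparametrizations $\varphi_s$ tend smoothly to the identity as $s\to0$. Since $e$ lies in a fixed finite dimensional space, there is $c>0$ such that
\[
\|\widetilde F(k_s)\|_{C^{0,\alpha}}\le c\,\|e\|,\qquad\Bigl|\int_{\widetilde X}\widetilde F(k_s)\,ye\Bigr|\ge c^{-1}\|e\|^2
\]
for small $s$. As $ye\in E_{\widetilde X}$, Lemma~\ref{complete} applies. So every special Legendrian submanifold near $\widetilde X$ belongs to our family. A member of the family is special exactly when $e=0$. Lemma~\ref{chart} completes the proof.
\end{proof}

\subsection{The main theorem and its corollary}
\begin{proof}[Proof of Theorem~\ref{t2}]
Theorem~\ref{compare} and Proposition~\ref{leg} with $\K=\R$ give an admissible $X\subset S^7$ such that $\M_X^{\Z_4}$ is stably isomorphic to $(\Sigma,x)$. Apply Proposition~\ref{spec} and Theorem~\ref{susp} successively for $m=4,\dots,n$.
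\end{proof}

\begin{proof}[Proof of Corollary~\ref{c4}]
Every $\M_X$ is a real analytic germ by Theorem~\ref{t1}. Conversely, every real analytic germ is homeomorphic to a real algebraic germ~\cite{Ms}. Every real algebraic set is homeomorphic to one defined over a real number field $\mathbb{Q}(a)$~\cite{PR}. Replace $a$ by a new variable and add its minimal polynomial to the equations. This leaves the germ unchanged and makes the coefficients rational, so Theorem~\ref{t2} applies.
\end{proof}

\end{document}
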